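# The Pólya–Szegő conjecture for polygons with many sides, with Dirichlet and Robin boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize the first eigenvalue of the Laplacian among planar polygons with at most $n$ sides and prescribed area. For all sufficiently large $n$ we prove that the regular $n$-gon is the only minimizer of the Dirichlet eigenvalue, as conjectured by Pólya and Szegő. The competing polygons need not be convex. For area $\pi$, the same holds for the Robin eigenvalue, uniformly in the parameter $\alpha\ge2$, and for every $\alpha>0$ among convex polygons. We treat the polygon as a mesh of straight elements approximating a disc, lift each element to a curved one, and determine how the geometric error depends on the shape of the element.

## 1. Introduction

### 1.1. The polygonal Faber–Krahn problem

We consider the smallest eigenvalue $\lambda_\alpha(P)$ of
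$$
-\Delta u=\lambda u\quad\text{in }P,\qquad \frac{\partial u}{\partial\nu}+\alpha u=0\quad\text{on }\partial P,
$$
where $P\subset\mathbb R^2$ is a polygon, that is, the interior of a simple closed polygonal curve. Here $\alpha\in(0,\infty]$, and $\alpha=\infty$ stands for the Dirichlet condition.

Pólya and Szegő [15] conjectured that the regular $n$-gon minimizes $\lambda_\infty$ among $n$-gons of given area. They proved this for $n=3,4$ by Steiner symmetrization, which for larger $n$ increases the number of sides; see [10, Section 3.3]. Bogosel and Bucur [1] reduce the conjecture, for each fixed $n$, to finitely many certified computations, and in [2] they certify local minimality for $n=5,6$. Indrei [11] obtains minimality for large $n$ within a subset of the $n$-gons. We know of no earlier proof of global minimality for any $n\ge5$, although this account may miss very recent preprints. Less is known for finite $\alpha$; see the survey [5].

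Our aim is to prove the conjecture for all $n\ge n_0$ and all polygons, together with its Robin analogue. The number $n_0$ is not computed, so the cases $5\le n<n_0$ are not settled here. For area $\pi$ and $\alpha<2$ we treat convex polygons only.

One of our tools, the lift, is modelled on that in Edelmann's finite element analysis of a generalized Robin problem [7]. There, functions on an approximate domain are *lifted* element by element to the smooth domain. The geometry then enters only as a perturbation of the bulk and boundary forms, and the proof splits into stability and consistency. We regard an almost optimal polygon as a fan of linear elements approximating the disc. An upper bound for the geometric error is not enough for our purpose. We show that the error of one element is smallest when the element is isosceles, and that it is then convex in the opening angle.

### 1.2. Related problems and methods

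The lifts in [7] follow Elliott and Ranner [8]. Decompositions into triangles were used by Solynin [16] and by Solynin and Zalgaller [17] to solve the corresponding problems for the conformal radius and the logarithmic capacity. For the eigenvalue, cutting the whole polygon into triangles loses too much, so we cut only in a thin boundary layer.

To localize almost optimal polygons we use the level set method of Bossel [3] and Daners [6], keeping the isoperimetric remainder as in [4]. For Dirichlet conditions the resulting inradius bound is known from [9].

### 1.3. Outline of the paper

Section 2 treats the disc and shows that almost optimal polygons are close to it. Section 3 introduces the fan triangulation and the lifts. Section 4 analyzes a single element. The main results are stated in Section 5.1 and are proved by a stability estimate, a consistency estimate, and a last step that removes an exponentially small defect. Section 6 checks the constants on two examples.

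## 2. Continuous problem

### 2.1. Preliminaries

Put $b=1/\alpha$. Then $\lambda_\alpha(P)$ is the minimum of $E(v)/\|v\|_{L^2}^2$, where
$$
E(v)=\int_P|\nabla v|^2+b^{-1}\int_{\partial P}v^2 .
$$
If $b=0$, every term with the factor $b^{-1}$ is to be read as the corresponding Dirichlet constraint. The first eigenfunction is positive and analytic in $P$, smooth up to the open sides, and continuous on $\overline P$. We use polar coordinates $(r,\varphi)$ and write $B_r$ for the disc of radius $r$ about $0$.

Let $P_n$ be the regular $n$-gon of area $\pi$. The radial stretching of $B_1$ onto $P_n$ has Jacobian $I+O(1/n)$. Hence corresponding eigenvalues of the two domains have ratio $1+O(1/n)$, uniformly in $\alpha$. Since $t\lambda_\alpha(B_t)$ is continuous and nonincreasing in $t$, we have $\lambda_\alpha(B_t)=\lambda_\alpha(P_n)$ for some $t=1+O(1/n)$.

We dilate all domains by $1/t$ and replace $\alpha$ by $t\alpha$. Then $P_n$ becomes a regular polygon $P_*$ with
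$$
\lambda_\alpha(P_*)=\lambda_\alpha(B_1)=:k^2,\qquad |P_*|=\pi R_*^2,\qquad R_*=1+O(1/n).\tag{2.1}
$$
We work in this normalization, put $\theta_*=2\pi/n$, and assume $0\le b\le b_0$ for a fixed $b_0\ge1$.

A polygon $P$ is called *admissible* if it has at most $n$ sides, $|P|=|P_*|$ and $\lambda_\alpha(P)\le k^2+\delta$. The letters $C,\kappa$ denote positive constants depending only on $b_0$. The symbol $o(1)$ denotes quantities that tend to zero as $n\to\infty$ and $\delta\to0$, uniformly in $b$ and $P$.

The number $k\in(0,j_{0,1}]$ is continuous in $b$ and satisfies $J_0(k)=bkJ_1(k)$. The eigenfunction
$$
U(r)=J_0(kr)/(kJ_1(k))
$$
has $U(1)=b$ and $U'(1)=-1$. We recall from [18, Chapter XV] that
$$
\frac{zJ_m'(z)}{J_m(z)}=m-\sum_{i\ge1}\frac{2z^2}{j_{m,i}^2-z^2},\tag{2.2}
$$
and that the zeros $j_{m,i}$ increase with $m$. Thus $f=-U'/U$ satisfies
$$
f'>0,\qquad f\ge\kappa r,\qquad f(1)=\alpha,\qquad f'+f/r-f^2=k^2 .\tag{2.3}
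$$
The number $\mu_0=1-b+k^2b^2$ is positive, because it equals $b^2f'(1)$ if $b>0$.

We fix a small $\tau>0$ depending only on $b_0$. The conditions on it appear in this subsection, in Section 2.2 and in Lemma 3.2. Set
$$
r_0=1-\tau,\quad c_0=U(r_0),\quad \mathcal J=[1-\tfrac\tau2,1+\tfrac\tau2],\quad N_m=\frac{kr_0J_m'(kr_0)}{J_m(kr_0)} .
$$
By (2.2), $N_{m+1}>N_m+1$ for $m\ge1$. This also holds at $\tau=0$, where $N_1=k^2b-1$. Hence $N_2\ge\kappa$ for small $\tau$.

Write $Q^0_G(v)=\int_G(|\nabla v|^2-k^2v^2)$. Since $kr_0<j_{0,1}$, solutions of $\Delta v+k^2v=0$ minimize $Q^0_{B_{r_0}}$ for a given trace. If the trace $c(\varphi)$ of $v$ has mean $c_0$ and vanishing Fourier coefficients of index $\pm1$, it follows that
$$
Q^0_{B_{r_0}}(v)\ge2\pi N_0c_0^2+N_2\int_0^{2\pi}(c-c_0)^2\,d\varphi .\tag{2.4}
$$

### 2.2. Variational form along a ray

For $|R-1|\le3\tau/4$ define
$$
e(R)=\min\Big\{\int_{r_0}^R(v'^2-k^2v^2)\,r\,dr+b^{-1}Rv(R)^2:\ v(r_0)=1\Big\}.
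$$
For small $\tau$ this form is coercive on functions vanishing at $r_0$. Let $W_R$ solve $(rW')'+k^2rW=0$ with $W_R(R)=b$ and $W_R'(R)=-1$, and put $w(R)=W_R(r_0)>0$. The minimizer is $V_R=W_R/w(R)$. Note that $W_1=U$ and $w(1)=c_0$. Integration by parts and differentiation of the minimum give
$$
e(R)=-r_0V_R'(r_0),\qquad e'(R)=-\frac{R\beta(R)}{w(R)^2},\qquad\beta(R)=1-\frac bR+k^2b^2 .\tag{2.5}
$$
For fixed $k$, the derivative of the minimum with respect to $b$ is $-R/w^2$. Therefore
$$
\text{replacing }b\text{ by }b'\in[0,b]\text{ increases }e(R)\text{ by at least }\kappa(b-b').\tag{2.6}
$$

Let $\Phi(R,c)=c^2e(R)+\mu_0R^2/2$. By (2.5), $\Phi_R(1,c_0)=0$. With derivatives taken at $(1,c_0)$, define
$$
H(x,\gamma)=\tfrac12\Phi_{RR}\,x^2+\Phi_{Rc}\,x\gamma+\big(\tfrac12\Phi_{cc}+N_2\big)\gamma^2 .
$$

**Lemma 2.1.** *For sufficiently small $\tau$ the following hold, uniformly in $b$.*

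*(a) If $b\le2/3$, then $H$ is positive definite, and $\Phi(R,c_0)\ge\Phi(1,c_0)+\kappa(R-1)^2$ on $\mathcal J$.*

*(b) If $1/2\le b\le b_0$, then $H(x,\gamma)+2bx^2$ is positive definite, and $H(1,0)+b/2>0$.*

*Proof.* Put $h=w/\sqrt\beta$ and $p=he=-r_0W_R'(r_0)/\sqrt\beta$. These functions are smooth in $(R,r_0)$ near $(1,1)$, also for $b=0$. At $R=r_0=1$ we have
$$
\sqrt{\mu_0}\,h'=1-\frac{b^2}{2\mu_0},\qquad \sqrt{\mu_0}\,p'=1-k^2b-\frac b{2\mu_0}.
$$

(a) The first expression is positive. Since $N_2>k^2b$ at $r_0=1$,
$$
\sqrt{\mu_0}\,(p'+N_2h')>\frac{2-3b+k^2b^2(2-b)}{2\mu_0}>0 .
$$
By continuity, $h'>0$ on $\mathcal J$ and $p'(1)+N_2h'(1)>0$ for small $\tau$.

Now $\Phi_R=R(\mu_0-c^2/h^2)$. This gives the lower bound for $\Phi(\cdot,c_0)$, and $\Phi_{RR}(1,c_0)=2\mu_0h'/h>0$. On the curve $c=\sqrt{\mu_0}\,h(R)$ we have $\Phi_R=0$ and $\Phi_c=2\sqrt{\mu_0}\,p$. Differentiation along this curve yields $\Phi_{cc}-\Phi_{Rc}^2/\Phi_{RR}=2p'/h'$. Hence $H$ is positive definite.

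(b) As $\tau\to0$, we have $\Phi_{RR}\to2\mu_0/b-b$, $\Phi_{Rc}\to-2\mu_0/b$ and $\Phi_{cc}\to2/b$. In the limit $1/b+N_1=\mu_0/b$, so $H$ tends to
$$
\frac{\mu_0}b(x-\gamma)^2-\frac b2x^2+(N_2-N_1)\gamma^2 .
$$
This form has both properties. ∎

### 2.3. Almost optimal polygons

If $0\in P$, let $\varrho(\varphi)$ be the distance from $0$ to the first point of $\partial P$ in the direction $\varphi$.

**Lemma 2.2.** *An admissible polygon $P$ can be translated, and its first eigenfunction $u>0$ normalized, so that:*

*(a) $P$ contains a disc $B_{r_1}$ with $1-o(1)\le r_1<1$, and $u\le b+o(1)$ on $P\setminus B_{r_1}$;*

*(b) $c(\varphi):=u(r_0,\varphi)$ has mean $c_0$, its Fourier coefficients of index $\pm1$ vanish, and $\|c-c_0\|_\infty=o(1)$;*

*(c) $\kappa\le\|u\|_{L^2(P)}\le C$.*

*Proof.* It suffices to consider a sequence of admissible polygons along which $n\to\infty$, $\delta\to0$ and $b$ converges. Write $\lambda=\lambda_\alpha(P)$, and normalize at first by $\|u\|_{L^2}=1$.

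(i) *The inscribed disc.* Let $v=(u-t_0)_+$ with $t_0\ge0$, and suppose $|\{v>0\}|<\pi a^2$. Let $\pi r(t)^2$ be the area of $\{v>t\}$, and let $L(t)$ be its full perimeter, including the part on $\partial P$. Put $f_a(r)=f(r/a)/a\le\alpha/a$. We integrate
$$
|\nabla v|^2\ge2f_a(r(v))\,v|\nabla v|-f_a(r(v))^2v^2
$$
using the coarea formula. The level sets of $u$ have measure zero, so by (2.3)
$$
\int_{\{v>t\}}f_a(r(v))^2=\int_{B_{r(t)}}f_a^2=2\pi r(t)f_a(r(t))-\frac{k^2}{a^2}\pi r(t)^2 .
$$
Adding the boundary term gives
$$
\max(1,a^{-1})E(v)\ge\frac{k^2}{a^2}\|v\|_{L^2}^2+\int_0^\infty2tf_a(r(t))\big(L(t)-2\pi r(t)\big)\,dt .\tag{2.7}
$$
The integrand is nonnegative by the isoperimetric inequality.

Fix $a<1$ and suppose $|\{u>t_0\}|<\pi a^2$. Testing the eigenvalue equation with $v$ gives $E(v)\le\lambda\|v\|_{L^2}$, so (2.7) implies $\|v\|_{L^2}\le a+o(1)$. Since $\|v\|_{L^2}\ge1-t_0|P|^{1/2}$, we get $t_0\ge(1-a)/2$. Thus $|\{u>t\}|\ge\pi a^2$ for all $t<(1-a)/2$.

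Next use (2.7) with $t_0=0$ and with a radius $1+o(1)$ in place of $a$. The integral is then $o(1)$. Hence some level $t$ of $u$ satisfies $r(t)\ge a$ and $L(t)-2\pi r(t)=o(1)$. By Sard's theorem we may assume that $\{u>t\}$ is bounded by finitely many disjoint piecewise smooth Jordan curves.

If $A$ is the largest area enclosed by one of these curves, the isoperimetric inequality gives $\pi r(t)^2\le\sqrt{A/4\pi}\,L(t)$. So $A\ge\pi r(t)^2-o(1)$. Bonnesen's inequality [14] states that a rectifiable Jordan curve with length $L$, area $A$ and inradius $\rho$ satisfies
$$
(L-2\pi\rho)^2\le L^2-4\pi A .
$$
Our curve therefore encloses a disc of radius $a-o(1)$. This disc lies in $P$, because $P$ is a Jordan domain. As $a<1$ was arbitrary, we may assume $B_{1-o(1)}\subset P$.

(ii) *Convergence of $u$.* The Sobolev inequality $\|g\|_{L^2(\mathbb R^2)}\le C|Dg|(\mathbb R^2)$, applied to the zero extension of $v^2$, gives
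$$
\|v\|_{L^4(P)}^2\le CE(v).\tag{2.8}
$$
So $u$ is bounded in $L^4$, and no $L^2$ mass concentrates on sets of small area. By interior estimates, a subsequence converges in $C^2_{\rm loc}(B_1)$ to some $u_\infty\in H^1(B_1)$ with $\|u_\infty\|_{L^2}=1$.

Fix $r<1$. We have $\varrho\ge1-o(1)$ and $\frac12\int\varrho^2\le|P|$, so the directions with $\varrho>1/r$ have measure $o(1)$. Integrating along the other rays gives
$$
\|u_\infty(r,\cdot)\|_{L^2(0,2\pi)}\le\liminf\|u\|_{L^2(\partial P)}+C\sqrt{\log(1/r)} .
$$
Let $r\to1$. For the limiting value of $b$, the function $u_\infty$ has energy at most $k^2$ on $B_1$, with zero trace if that value is $0$. Hence $u_\infty$ is a positive multiple of $U$.

It follows that $u$ has a local maximum at distance $o(1)$ from $0$. We move the origin there. Then $\nabla u(0)=0$, so the terms $J_1(\sqrt\lambda r)e^{\pm i\varphi}$ are absent from the Fourier–Bessel series of $u$. Rescaling $u$ gives (b) and (c).

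(iii) *The upper bound.* Fix $r<1$ and let $M=\max_{\partial B_r}u=U(r)+o(1)$. For $t\ge M$, test the equation with $v=(u-t)_+1_{P\setminus B_r}$, and put $a(t)=|\{v>0\}|$. By (2.8),
$$
\|v\|_{L^4}^2\le C\int uv\le C\|v\|_{L^4}\,a(t)^{1/2}.
$$
Thus $a(t')\le C(t'-t)^{-4}a(t)^2$ for $t'>t\ge M$. By Stampacchia's lemma [12, Chapter II, Lemma B.1], this inequality forces $a(t)=0$ for $t\ge M+Ca(M)^{1/4}$. Hence $u\le U(r)+C(1-r)^{1/4}+o(1)$ outside $B_r$. Letting $r\to1$ sufficiently slowly proves (a). ∎

From now on $P$ and $u$ are normalized as in this lemma.

## 3. Domain approximation

### 3.1. Fan triangulation

**Lemma 3.1.** *Up to finitely many segments, the set $\{r<\varrho(\varphi)\}$ is the union of at most $n$ disjoint open triangles $T_j\subset P$ with apex $0$. Their bases lie on different sides of $P$. Their angles $\theta_j$ at $0$ satisfy $\sum\theta_j=2\pi$ and $\max\theta_j=o(1)$.*

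*Proof.* Discard the finitely many rays through vertices. Suppose two other rays first meet $\partial P$ on the same side. The triangle they span has its boundary in $\overline P$. The exterior of $P$ is connected and unbounded, so it does not meet this triangle. Every point of $\partial P$ is a limit of exterior points, so the open triangle lies in $P$. Each side is therefore seen in at most one interval of directions, and this gives the triangles.

Along a straight line, $(\log\varrho)''\ge1$. Since $\varrho\ge r_1$, we obtain $|T_j|-\theta_jr_1^2/2\ge\kappa\theta_j^3$. The left-hand sides sum to at most $|P|-\pi r_1^2=o(1)$. ∎

If there are fewer than $n$ triangles, we put $\theta_j=0$ for the remaining indices $j\le n$. The part of $P$ not visible from $0$ is denoted by $Z$.

Consider one triangle $T$ with angle $\theta$, and measure $\varphi\in I=(-\theta/2,\theta/2)$ from its bisector. Its base $\Gamma$ is given by
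$$
\varrho(\varphi)=\frac d{\cos\varphi-s\sin\varphi},\qquad d^2=R^2\,\frac{\theta\,(1-s^2\tan^2(\theta/2))}{2\tan(\theta/2)} .\tag{3.1}
$$
Here $s\in\mathbb R$ is the *tilt* of $T$, and $R$ is defined by $|T|=\theta R^2/2$. The angle $\omega=\varphi+\arctan s$ between the ray and the normal to $\Gamma$ satisfies $\varrho'=\varrho\tan\omega$. The length element on $\Gamma$ is $\varrho\,d\varphi/\cos\omega$.

### 3.2. Curved cells and lifts

The *cell* belonging to $T$ is $K=T\setminus\overline{B_{r_0}}$, and we put
$$
Q_K(v)=Q_K^0(v)+b^{-1}\int_\Gamma v^2 .
$$
For the rest of this section and in Section 4, assume that $\varepsilon:=\theta+|s|$ is small and that $|R-1|\le3\tau/4$. Taylor expansion of (3.1) gives
$$
\varrho=R(1+\xi)+O(\theta^2\varepsilon^2),\quad\varrho'=R\xi'+O(\theta\varepsilon^2),\quad\xi=s\varphi+\frac{\varphi^2}2-\frac{\theta^2}{24}.\tag{3.2}
$$

The *curved cell* is the annular sector $K^c=\{r_0<r<R,\ \varphi\in I\}$. The *lift* of a function $z$ on $K$ is the function on $K^c$ given by
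$$
z^l(r,\varphi)=z\Big(r+\frac{r-r_0}{R-r_0}\big(\varrho(\varphi)-R\big),\varphi\Big).
$$
Let $\mathcal V$ be the space of $z\in H^1(K)$ with mean zero on the inner arc $r=r_0$. The lift preserves this condition.

**Lemma 3.2.** *Lifting changes each of $\int_K|\nabla z|^2$, $\int_Kz^2$ and $\int_\Gamma z^2$ by a factor $1+O(\varepsilon)$. If $\tau$ and then $\varepsilon$ are small enough, $Q_K^0(z)\ge\kappa\|z\|_{H^1(K)}^2$ on $\mathcal V$.*

*Proof.* By (3.2), the change of variables has Jacobian $I+O(\varepsilon)$. On $K^c$, split $z^l$ into its angular mean, which vanishes at $r_0$, and the rest. The one-dimensional Poincaré inequalities bound $\int(z^l)^2$ by an absolute constant times $(\tau^2+\theta^2)\int|\nabla z^l|^2$. ∎

## 4. The cell problem

We define
$$
q(\theta,s,R)=\theta^{-1}\min\{Q_K(v):\ v\text{ has mean }1\text{ on the inner arc}\}.
$$
This function is even in $s$. Its analogue for the curved cell is $e(R)$, so $q-e$ is the geometric error of the element.

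**Proposition 4.1.** *We have $q=e(R)+q_1+O((b+\theta)\varepsilon^3)$, where*
$$
q_1=a_1b\Big(s^2+\frac{\theta^2}{12}\Big)+a_2\Big(\theta^2\sum_{m\ge2\text{ even}}S_m+4s^2\sum_{m\ge1\text{ odd}}S_m\Big),
$$
$$
S_m=\frac{\theta^2}{m^3(\theta+\pi mb/R)},\qquad a_1=\frac R{2w(R)^2},\qquad a_2=\frac{2R^2\beta(R)^2}{\pi^3w(R)^2}.
$$

*Proof.* Let $V=V_R$, continued beyond $R$ as a solution of its differential equation. On $\Gamma$ it satisfies the boundary condition up to the defect $g=V+b\,\partial_\nu V$. For $z\in\mathcal V$, Green's formula gives
$$
Q^0_K(V+z)=\theta e(R)+\int_\Gamma(V+2z)\,\partial_\nu V+Q_K^0(z).
$$
Adding the boundary term and completing the square, we obtain
$$
\theta(q-e)=-\int_\Gamma g\,\partial_\nu V+M(g),\qquad M(g)=\min_{z\in\mathcal V}\Big(Q_K^0(z)+b^{-1}\int_\Gamma(z+g)^2\Big).\tag{4.1}
$$
This identity also holds for $b=0$. Put $g_0=V+bV'$. Then
$$
g=g_0(\varrho)-bV'(\varrho)(1-\cos\omega),\qquad g_0(R)=0,\qquad g_0'(R)=-\beta/w .
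$$

(i) The first term on the right of (4.1) equals
$$
-\int_Ig_0(\varrho)V'(\varrho)\varrho\,d\varphi+b\int_IV'(\varrho)^2\varrho\,(1-\cos\omega)\,d\varphi .
$$
The first integrand is a constant multiple of $\varrho^2-R^2$ plus $O(\theta^2\varepsilon^2)$, and $\int_I(\varrho^2-R^2)=0$. So the first integral is $O(\theta^3\varepsilon^2)$. Since $1-\cos\omega=(s+\varphi)^2/2+O(\varepsilon^4)$, the second term is $\theta a_1b(s^2+\theta^2/12)+O(b\theta\varepsilon^4)$.

(ii) By Lemma 3.2, $M$ is a nonnegative quadratic form. The choices $z=0$ and $z=-g(\varphi)(1-(\varrho-r)/\theta)_+$ show that, for any datum $g$,
$$
M(g)\le Cb^{-1}\theta\|g\|_\infty^2\quad(b>0),\qquad M(g)\le C\big(\|g\|_\infty+\theta\|g'\|_\infty\big)^2 .
$$
By (3.2), our defect has the form $g=-(R\beta/w)\xi+g_2+g_3$, where $|g_2|+\theta|g_2'|\le C\theta^2\varepsilon^2$ and $|g_3|\le Cb\varepsilon^2$. Hence $M(\xi)\le C\theta^2\varepsilon^2$, $M(g_2)\le C\theta^4\varepsilon^4$ and $M(g_3)\le Cb\theta\varepsilon^4$. The Cauchy–Schwarz inequality yields
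$$
M(g)=(R\beta/w)^2M(\xi)+O(\theta(b+\theta)\varepsilon^3).
$$

(iii) By Lemma 3.2, we may compute $M(\xi)$ on $K^c$, at the cost of a factor $1+O(\varepsilon)$. There the modes $\sqrt{2/\theta}\cos(\eta_m(\varphi+\theta/2))$, with $\eta_m=\pi m/\theta$, decouple. The coefficients of $\xi$ satisfy
$$
\xi_0=0,\qquad\xi_m^2=\frac2{\theta\eta_m^4}\cdot\begin{cases}\theta^2,&m\ge2\text{ even},\\4s^2,&m\text{ odd}.\end{cases}
$$
For $m\ge1$, dropping the term $k^2z^2$ changes the energy by a factor $1+O(\theta^2)$. The least Dirichlet integral of mode $m$ with coefficient $1$ at $r=R$ is $\eta_m\tanh(\eta_m\log(R/r_0))=\eta_m(1+O(\theta))$. Minimizing over the boundary coefficient gives
$$
M(\xi)=(1+O(\varepsilon))\sum_{m\ge1}\frac{\eta_m\xi_m^2}{1+b\eta_m/R}.
$$
Inserting (i)–(iii) into (4.1) proves the proposition. ∎

We need to differentiate this expansion. Put $D(\theta,R)=q(\theta,0,R)-e(R)$.

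**Proposition 4.2.** *For $R\in\mathcal J$ and small $\varepsilon$,*
$$
|\partial_\theta^i\partial_R^jD|\le C\theta^{2-i}(b+\theta)\quad(i+j\le2),\qquad\partial_\theta^2(\theta D)\ge\kappa\theta(b+\theta),\tag{4.2}
$$
$$
q(\theta,s,R)-q(\theta,0,R)\ge\kappa(b+\theta)s^2\qquad\text{if }|s|\le\theta^{1/3},\tag{4.3}
$$
$$
q(\theta,s,R)-q(\theta,0,R)\ge(a_1b-C\varepsilon^{1/6})s^2 .\tag{4.4}
$$

*Proof.* (i) *Holomorphic extension.* Pull the cell back to $(y,t)\in(0,1)\times(-\frac12,\frac12)$ by $\varphi=\theta t$ and $r=r_0+y\ell$, where $\ell=\varrho(\theta t)-r_0$. Then $\theta^{-1}Q_K(v)$ becomes
$$
\iint\Big[\frac{v_y^2}{\ell^2}+\frac1{r^2}\Big(\frac{v_t}\theta-\frac{y\varrho'}\ell v_y\Big)^2-k^2v^2\Big]r\ell\,dy\,dt+b^{-1}\int v(1,t)^2\sqrt{\varrho^2+\varrho'^2}\,dt .
$$
Fix a real point $(\theta_1,s_1,R_1)$, and use the squared norm
$$
\iint\big(|v_y|^2+\theta_1^{-2}|v_t|^2+|v|^2\big)+b^{-1}\int|v(1,t)|^2 .
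$$
By (3.1), the bilinear form is holomorphic and uniformly bounded in this norm on a complex polydisc with radii $\kappa(\theta_1,1,1)$. At the centre it is uniformly coercive on $\mathcal V$. By Cauchy's estimate and a Neumann series, it is uniformly invertible on $\mathcal V$ throughout the polydisc, after reducing $\kappa$.

Write $v=1-y+z$ with $z\in\mathcal V$, and solve the Euler–Lagrange equation for $z$. The norm of $1-y$ is bounded independently of $b$ and $\theta_1$. Hence $q$ extends holomorphically to the polydisc, with $|q|\le C$. The same holds for $e$ and $q_1$, by their formulas.

(ii) *The remainder.* Suppose $|s_1|\le\theta_1^{1/3}$, and drop the index $1$ from the centre. Rescale $\mathcal R=q-e-q_1$ from the polydisc with radii $\kappa(\theta,\varepsilon,1)$ to the unit polydisc. It is bounded by $C$ there, and by $C(b+\theta)\varepsilon^3$ at real points.

On the real cube of half-width $\theta^{1/12}$, it differs from its Taylor polynomial of degree $47$ by at most $C\theta^4\le C(b+\theta)\varepsilon^3$. Equivalence of norms on polynomials of this degree bounds the Taylor coefficients. For $i+j+m\le2$ we obtain
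$$
\theta^i\varepsilon^m|\partial_\theta^i\partial_s^m\partial_R^j\mathcal R|\le C(b+\theta)\varepsilon^3\theta^{-1/6}\le C(b+\theta)\varepsilon^2\theta^{1/6}.\tag{4.5}
$$

(iii) *The main term.* The function $q_1(\theta,0,R)$ satisfies the upper bounds in (4.2). For $a\ge0$ we have $\partial_\theta^2\big(\theta^5/(\theta+a)\big)\ge10\theta^3/(\theta+a)$. Also, $b+\theta^2/(b+\theta)\ge\frac34(b+\theta)$. Therefore
$$
\partial_\theta^2\big(\theta q_1(\theta,0,R)\big)\ge\kappa\theta(b+\theta),\qquad\partial_s^2q_1\ge\max\{2a_1b,\ \kappa(b+\theta)\}.
$$
Together with (4.5) and $\partial_sq(\theta,0,R)=0$, this proves (4.2), (4.3), and (4.4) for $|s|\le\theta^{1/3}$. For larger $|s|$, (4.4) follows directly from Proposition 4.1. ∎

## 5. Analysis of the eigenvalue deficit

### 5.1. Statement of the main result

Recall that $P_n$ is the regular $n$-gon of area $\pi$.

**Theorem 5.1.** *There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and $2\le\alpha\le\infty$, every polygon $P$ with at most $n$ sides and area $\pi$ satisfies*
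$$
\lambda_\alpha(P)\ge\lambda_\alpha(P_n).
$$
*Equality holds only if $P$ is congruent to $P_n$. In particular, the Pólya–Szegő conjecture holds for all $n\ge n_0$.*

**Theorem 5.2.** *For every $\alpha_0>0$ there is $n_1$ such that the same conclusions hold for all $n\ge n_1$, all $\alpha_0\le\alpha\le\infty$, and all convex polygons with at most $n$ sides and area $\pi$.*

**Remark 5.3.** By scaling, both theorems hold for any area, with the conditions on $\alpha$ imposed on $\alpha\sqrt{|P|/\pi}$.

We return to the normalization (2.1), which changes $b$ by a factor $1+O(1/n)$. It suffices to treat two cases:

- **(A)** $b\le\frac12+\delta$, and $P$ is arbitrary;
- **(B)** $\frac12\le b\le b_0$, and $P$ is convex.

### 5.2. Stability

Let $T_j$ have parameters $(\theta_j,s_j,R_j)$, cell $K_j$ and interval of directions $I_j$. In case (A), call $T_j$ *tame* if $|s_j|\le\theta_j^{1/3}$ and $\varrho(I_j)\subset\mathcal J$, and *wild* otherwise. In case (B), call all triangles tame. With $\bar\theta=\max(\theta,\theta_*)$, put
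$$
\Theta=\sum_{j=1}^n\bar\theta_j(b+\bar\theta_j)(\theta_j-\theta_*)^2,
$$
$$
X(P)=\Theta+\sum_{\rm tame}\big(\theta_j^2s_j^2+\theta_j(R_j-R_*)^2\big)+\sum_{\rm wild}\theta_j^4 .
$$
The *defect* of the regular polygon is
$$
d_*=2\pi c_0^2(N_0+q_*),\qquad q_*=q(\theta_*,0,R_*).
$$

**Proposition 5.4.** *If $\delta$ is small and $n$ is large, every admissible polygon in case (A) or (B) satisfies*
$$
(\lambda_\alpha(P)-k^2)\|u\|_{L^2}^2\ge d_*+\kappa X(P).
$$

*Proof.* (i) *Decomposition.* Let
$$
\Psi(R,c)=c^2q(\theta_*,0,R)+\mu R^2/2,
$$
where $\mu$ is chosen so that $\Psi_R(R_*,c_0)=0$. By (4.2), $\mu=\mu_0+o(1)$, and $\Psi-\Phi=o(1)$ in $C^2$ for $R\in\mathcal J$ and bounded $c$. Define the affine function
$$
\Pi(c)=\Psi(R_*,c_0)+\Psi_c(R_*,c_0)(c-c_0).
$$
Since $c(\varphi)$ has mean $c_0$,
$$
\int_0^{2\pi}\Pi(c(\varphi))\,d\varphi=2\pi c_0^2q_*+\mu|P|.\tag{5.1}
$$

In case (A), Lemma 2.2(a) gives
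$$
\mu-k^2u^2\ge1-b-o(1)>0\qquad\text{on }P\setminus B_{r_1},\tag{5.2}
$$
and this set contains $Z$. In case (B), $Z$ is empty. Dropping nonnegative terms and using (2.4), we obtain in both cases
$$
(\lambda_\alpha(P)-k^2)\|u\|_{L^2}^2+\mu|P|\ge2\pi N_0c_0^2+N_2\int_0^{2\pi}(c-c_0)^2+\sum_j\big(Q_{K_j}(u)+\mu|T_j|\big).\tag{5.3}
$$

(ii) *The angles.* Set
$$
A(\theta)=c_0^2\big(D(\theta,R_*)-D(\theta_*,R_*)\big),\qquad\sigma(\theta)=\bar\theta(b+\bar\theta)|\theta-\theta_*| .
$$
The bounds on $D_\theta$ and $D_{\theta R}$ in (4.2) give
$$
c^2q(\theta,0,R)+\tfrac\mu2R^2=\Psi(R,c)+A(\theta)+O\big(\sigma(\theta)(|R-R_*|+|c-c_0|)\big).\tag{5.4}
$$
Let $G(\theta)=\theta D(\theta,R_*)$, with $G(0)=0$. Since $\sum_{j=1}^n(\theta_j-\theta_*)=0$, the convexity in (4.2) yields
$$
\sum_j\theta_jA(\theta_j)=c_0^2\sum_{j=1}^n\big[G(\theta_j)-G(\theta_*)-G'(\theta_*)(\theta_j-\theta_*)\big]\ge\kappa\Theta .\tag{5.5}
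$$
By Lemma 3.1 we also have
$$
\sum_j\theta_j\sigma(\theta_j)^2=o(1)\,\Theta .\tag{5.6}
$$

(iii) *Tame triangles in case (A).* For $R\in\mathcal J$ and $c=c_0+o(1)$, we claim that
$$
\Psi(R,c)+N_2(c-c_0)^2\ge\Pi(c)+\kappa\big((R-R_*)^2+(c-c_0)^2\big).
$$
In a fixed neighbourhood of $R=1$, this follows from Taylor's formula at $(R_*,c_0)$ and the definiteness of $H$. Outside that neighbourhood it follows from the second assertion of Lemma 2.1(a).

Combining the claim with (5.4) and Young's inequality gives
$$
c^2q(\theta,0,R)+\tfrac\mu2R^2\ge\Lambda(\theta,c)+\kappa(R-R_*)^2,\tag{5.7}
$$
where
$$
\Lambda(\theta,c)=\Pi(c)-N_2(c-c_0)^2+A(\theta)-C\sigma(\theta)^2 .
$$
Let $c_j$ be the mean of $c$ on $I_j$. By definition, $Q_{K_j}(u)\ge\theta_jc_j^2q(\theta_j,s_j,R_j)$. The function $\Lambda$ is concave in $c$. Hence (4.3), (5.7) and Jensen's inequality give, for tame $T_j$,
$$
Q_{K_j}(u)+\mu|T_j|\ge\int_{I_j}\Lambda(\theta_j,c(\varphi))\,d\varphi+\kappa\big(\theta_j^2s_j^2+\theta_j(R_j-R_*)^2\big).\tag{5.8}
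$$

(iv) *Wild triangles in case (A).* We omit the index $j$. Dropping the angular derivative gives $Q_K(u)+\mu|T|\ge\int_IL\,d\varphi$, where
$$
L(\varphi)=\int_{r_0}^{\varrho}(u_r^2-k^2u^2)\,r\,dr+\frac{\varrho\,u(\varrho,\varphi)^2}{b\cos\omega}+\frac\mu2\varrho^2 .
$$
We claim that
$$
L\ge\Lambda(\theta,c)+\kappa\min\{(\varrho-R_*)^2,1\}+\kappa b(1-\cos\omega)-C\theta^2(b+\theta).\tag{5.9}
$$
If $\varrho\in\mathcal J$, then $L\ge c^2e(\varrho)+\mu\varrho^2/2+\kappa b(1-\cos\omega)$ by (2.6). In this case (5.9) follows from (5.7) and the bound on $D$.

Otherwise $\ell:=\varrho-1>\tau/2$. On $[1,\varrho]$ write $\min(u,b)=by$ with $0\le y\le1$, taking $y=0$ if $b=0$. Put $y_0=y(1)$ and $y_1=y(\varrho)$.

The least energy on $(r_0,1)$ is a quadratic form in the two end values, which are $c_0+o(1)$ and $by_0+o(1)$. By the definition of $e(1)$, this energy is at least $c_0^2e(1)-by_0^2-o(1)$. On $(1,\varrho)$ we use (5.2) and $r\ge1$. Together these bounds give
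$$
L-\Phi(1,c_0)\ge-by_0^2+\frac{b^2(y_0-y_1)^2}\ell+(1-b)\ell+(1+\ell)by_1^2-o(1)\ell .
$$
Since $b\le\frac12+o(1)$, the right-hand side is at least
$$
\ell\Big[\Big(\frac{b(y_0-y_1)}\ell-\frac{y_0+y_1}2\Big)^2+\frac{1-y_0^2}2+\frac{(y_0-y_1)^2}4-o(1)\Big].
$$
If the second and third terms in the bracket are small, then $y_0$ and $y_1$ are close to $1$, and the first term is close to $1$. Thus $L\ge\Phi(1,c_0)+\kappa$. As $\Lambda=\Phi(1,c_0)+o(1)$, this proves (5.9).

Now integrate (5.9) over $I$. If $|s|>\theta^{1/3}$, then $\omega$ has constant sign and $|\omega|\ge\theta^{1/3}/2$. So $\varrho$ is monotone with $|\varrho'|\ge\kappa\theta^{1/3}$. The two positive terms in (5.9) then contribute at least $\kappa(\theta^{11/3}+b\theta^{5/3})$.

If $|s|\le\theta^{1/3}$, then $\varrho$ exceeds $1+\tau/2$ somewhere on $I$, and hence exceeds $1+\tau/4$ everywhere on $I$. The contribution is then at least $\kappa\theta$.

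In both cases the contribution dominates $C\theta^3(b+\theta)$, so
$$
Q_K(u)+\mu|T|\ge\int_I\Lambda(\theta,c(\varphi))\,d\varphi+\kappa\theta^4 .\tag{5.10}
$$
Insert (5.8) and (5.10) into (5.3). The terms with $N_2$ cancel. Then (5.1), (5.5) and (5.6) give the assertion in case (A).

(v) *Case (B).* By convexity and Lemma 2.2, $B_{1-o(1)}\subset P\subset B_{1+o(1)}$. Hence $s_j=o(1)$ and $R_j=1+o(1)$, uniformly in $j$. Let $s,x,\gamma$ be the step functions with values $s_j$, $R_j-R_*$, $c_j-c_0$ on $I_j$. Put
$$
Y=\Theta+\int_0^{2\pi}\big(s^2+x^2+(c-c_0)^2\big).
$$
In (5.3) we use (4.4), where $c_j^2a_1=\frac12+o(1)$. We then apply (5.4)–(5.6), Taylor's formula for $\Psi$, and (5.1). The result is
$$
(\lambda_\alpha(P)-k^2)\|u\|_{L^2}^2-d_*\ge\int\Big(\frac b2s^2+H(x,\gamma)\Big)+N_2\int(c-c_0-\gamma)^2+\kappa\Theta-o(1)Y.\tag{5.11}
$$

In this case $\varrho$ is continuous. Let $\varrho_*$ be the circumradius of $P_*$, and let $\tilde x$ be the periodic piecewise linear interpolant of $\log(\varrho/\varrho_*)$ at the endpoints of the $I_j$. By (3.1), $\tilde x'=(1+o(1))s$. At the midpoint of $I_j$,
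$$
\tilde x=\log\frac{R_j}{R_*}+\frac12\log\frac{\theta_j}{\sin\theta_j}-\frac12\log\frac{\theta_*}{\sin\theta_*}.
$$
So $\tilde x=(1+o(1))x+O(\theta_j|s_j|+\bar\theta_j|\theta_j-\theta_*|)$ on $I_j$. We may therefore replace $(s,x)$ by $(\tilde x',\tilde x)$ in (5.11), at the cost of $o(1)Y$.

We now consider the Fourier modes separately.

- *Index $0$.* The mean of $\gamma$ vanishes. The area constraint gives $2R_*\int x=-\int x^2$, so the mean of $\tilde x$ is $o(1)\sqrt Y$.
- *Index $\pm1$.* By Lemma 2.2(b) and $\max\theta_j=o(1)$, these coefficients of $\gamma$ are $o(1)\sqrt Y$. Those of $\tilde x$ carry the positive weight $b/2+H(1,0)$.
- *Index $|m|\ge2$.* By Lemma 2.1(b), $\frac b2m^2x^2+H(x,\gamma)\ge\kappa(m^2x^2+\gamma^2)$.

Thus the right-hand side of (5.11) is at least $\kappa Y\ge\kappa X(P)$. ∎

From now on $\delta$ is fixed so that Proposition 5.4 holds for all large $n$.

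### 5.3. Consistency

**Proposition 5.5.** *For large $n$ we have $-Ce^{-\kappa n}\le d_*\le0$.*

*Proof.* The upper bound is Proposition 5.4 for $P=P_*$.

Let $\psi$ be the minimizer that defines $q_*$. It is even in $\varphi$ and has bounded energy. For $r_0<r<1-\tau/2$, let $\chi$ be $\psi$ minus its angular mean. Then $\Delta\chi+k^2\chi=0$, with homogeneous Neumann conditions on the inner arc and on the lateral sides.

Let $\mathcal E(r)$ be the Dirichlet integral of $\chi$ over $K\cap B_r$. Green's formula and the angular Poincaré inequality give
$$
\mathcal E(r)\le C\theta_*^2\,\mathcal E(r)+C\theta_*\,\mathcal E'(r).
$$
Hence $\mathcal E(1-3\tau/4)\le Ce^{-\kappa n}$.

Choose a fixed cutoff $\zeta(r)$ with $\zeta(r_0)=1$ that vanishes for $r\ge1-3\tau/4$. Since $\zeta\chi$ is an admissible variation of $\psi$,
$$
Q_K(\psi-\zeta\chi)=\theta_*q_*+Q_K^0(\zeta\chi)\le\theta_*q_*+Ce^{-\kappa n}.
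$$
The function $\psi-\zeta\chi$ is even and equals $1$ on the inner arc. Its $n$ rotated copies, together with $U/c_0$ on $B_{r_0}$, form a trial function on $P_*$. Since $\lambda_\alpha(P_*)=k^2$, we conclude that $0\le2\pi(N_0+q_*)+Cne^{-\kappa n}$. ∎

Propositions 5.4 and 5.5 and Lemma 2.2(c) give
$$
X(P)\le C\big(\lambda_\alpha(P)-k^2\big)_++Ce^{-\kappa n}.\tag{5.12}
$$

### 5.4. Exact minimality

It remains to remove the exponentially small term. We identify an $n$-gon with the vector in $\mathbb C^n$ of its vertices, listed counterclockwise. Let $z_*$ be the vector of $P_*$, centred at $0$.

**Lemma 5.6.** *If $n$ is large and $X=X(P)\le n^{-8}$, then $P$ has exactly $n$ sides. After a rotation, its vertex vector satisfies $|z-z_*|\le Cn^4\sqrt X$.*

*Proof.* We have $|\theta_j-\theta_*|\le n\sqrt X\le n^{-3}$ for all $j\le n$. So there are $n$ triangles, none of them is wild, and $|s_j|+|R_j-R_*|\le Cn\sqrt X$. After a rotation, the normals of the base lines and their distances from $0$ differ from those of $P_*$ by at most $Cn^2\sqrt X$.

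The $n$ bases lie on $n$ different sides. Segments from an interior point of a Jordan domain to its boundary, disjoint apart from that point, have the same cyclic order at both ends. Hence consecutive bases lie on consecutive sides, and the vertices of $P$ are the intersections of consecutive base lines. These lines meet at angles comparable to $1/n$. Each vertex is therefore within $Cn^3\sqrt X$ of the corresponding vertex of $P_*$. ∎

*Proof of Theorems 5.1 and 5.2.* The complex span $\mathcal L$ of $z_*$ and $(1,\dots,1)$ contains all regular $n$-gons. For small $v\in\mathcal L^\perp$, let $P(v)$ be the polygon $z_*+v$, dilated to have area $|P_*|$. Put
$$
F(v)=\lambda_\alpha(P(v))-k^2 .
$$

(i) *Taylor expansion of $F$.* Lift functions from $P(v)$ to $P_*$ by the map that fixes $0$ and is affine on each triangle of the fan. Its Jacobian is $I+O(n|v|)$. The lifted energy and mass forms extend holomorphically, in the real coordinates of $v$, to a complex ball of radius $\kappa/n$. Their relative perturbations on this ball are $O(n|v|)$.

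By the comparison with the disc in Section 2.1, the first two eigenvalues of $P_*$ differ by at least $\kappa$. The Riesz projection of the lifted solution operator therefore extends $F$ to a holomorphic function with $|F|\le C$ on such a ball, after reducing $\kappa$.

The function $F$ is invariant under the unitary map $(v_j)\mapsto(e^{-i\theta_*}v_{j+1})$, which fixes no nonzero vector of $\mathcal L^\perp$. Hence $\nabla F(0)=0$. Cauchy's estimates give a quadratic form $F_2$ such that
$$
|F(v)-F_2(v)|\le Cn^3|v|^3,\qquad|F(v)|\le Cn|v|\qquad(|v|\le\kappa/n).\tag{5.13}
$$

(ii) *Positivity.* Let $|v|=n^{-12}$. Then $P(v)$ is convex and admissible, and its vertex vector has distance at least $|v|/2$ from $\mathcal L$. Lemma 5.6 implies $X(P(v))\ge\kappa n^{-8}|v|^2$. This is much larger than $e^{-\kappa n}$, so (5.12) gives $F(v)\ge\kappa n^{-8}|v|^2$.

By (5.13), the same bound holds for $F_2$, with a smaller $\kappa$. By homogeneity it holds for $F_2$ at every $v$. Using (5.13) once more, we obtain
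$$
F(v)>0\qquad\text{for }0<|v|\le n^{-12}.\tag{5.14}
$$

(iii) *Conclusion.* Let $P$ be a polygon in case (A) or (B) with at most $n$ sides, $|P|=|P_*|$ and $\lambda_\alpha(P)\le k^2$. By (5.12) and Lemma 5.6, after a rigid motion its vertex vector is within $Ce^{-\kappa n}$ of $z_*$. Projecting this vector onto $\mathcal L$ and applying a similarity, we see that $P$ is congruent to some $P(v)$ with $|v|\le Ce^{-\kappa n}$. Since $F(v)\le0$, (5.14) forces $v=0$. Thus $P$ is congruent to $P_*$. ∎

## 6. Examples

The constants in Proposition 4.1 can be checked against known formulas. Since $N_0=-e(1)$, Proposition 5.5 gives
$$
e(1)-e(R_*)=D(\theta_*,R_*)+O(e^{-\kappa n}),\qquad\text{where }e'(1)=-\mu_0/c_0^2 .
$$

**Example 6.1** (Dirichlet condition). For $b=0$ we find $R_*=1+2\zeta(3)n^{-3}+O(n^{-4})$, with $\zeta$ the Riemann zeta function. Hence
$$
\lambda_\infty(P_n)=j_{0,1}^2\big(1+4\zeta(3)n^{-3}+O(n^{-4})\big),
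$$
in agreement with the known expansion for regular polygons [13].

**Example 6.2** (Robin condition). For fixed $b>0$ we find
$$
R_*^2=1+\frac{\pi^2b}{3\mu_0n^2}+O(n^{-3}).
$$
As $b\to\infty$ we have $\mu_0/b\to1$, and the coefficient of $n^{-2}$ tends to $\pi^2/3$. This is the coefficient for the regular polygon circumscribed about $B_1$. That polygon is the expected limit, because $\lambda_\alpha(P)/\alpha\to|\partial P|/|P|$ as $\alpha\to0$.
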